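\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Polyhedra of maximal volume]{Polyhedra of maximal volume: Goldberg's conjecture in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
M.~Goldberg conjectured in 1935 that isoperimetrically optimal Euclidean polyhedra are \emph{medial}. For large polyhedra this means twelve pentagonal faces, with all the other faces hexagons. We prove the dual statement for the volume of ideal polyhedra in $\mathbb H^3$. If $N$ is large, an ideal polyhedron with $N$ vertices whose volume is within $1/250$ of the maximum is simplicial, has twelve vertices of degree five, and has all its other vertices of degree six. We also find the asymptotic form of the maximal volume up to $o(1)$, and a variational problem solved by the limiting positions of the twelve special vertices.
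\end{abstract}

\maketitle

\section{Introduction}

Let $V_N$ be the supremum of the volumes of convex ideal polyhedra with $N$ vertices in $\mathbb H^3$, and let $v_3=1.0149\ldots$ be the volume of the regular ideal tetrahedron. Allowing finite vertices gains nothing, since they can be pushed to infinity. Sleator, Tarjan and Thurston \cite{STT} used subdivisions of the icosahedron, with $N=10k^2+2$, to produce volumes $2v_3N-O(\log N)$. Rivin \cite{Riv25} asked which polyhedra have the largest volume and how $V_N$ grows, and he computed candidates for $N\le12$. The cases $8\le N\le 12$ are settled in \cite{small}.

A triangulation of the sphere with $N\ge12$ vertices is \emph{medial} if twelve vertices have degree $5$ and the rest have degree $6$, so that it is dual to a fullerene. Goldberg \cite{Gol} expected fullerenes to solve the isoperimetric problem for polyhedra with a given number of faces. Medial triangulations are likewise the traditional candidates for the largest Euclidean polyhedra inscribed in a sphere \cite{BH}, where the answer is known for a few small $N$ (see \cite{Hoe}). For many energies on the sphere, however, this picture is expected to break down as $N$ grows, with chains of extra vertices of degrees $5$ and $7$ appearing \cite{BNT}. We show that for hyperbolic volume it does not break down.

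\begin{theorem}\label{main}
There are constants $N_0$ and $c>0$ with the following property. Let $N\ge N_0$, and let $P$ be a convex ideal polyhedron with $N$ vertices such that $\vol P\ge V_N-1/250$. Then all the faces of $P$ are triangles, and the boundary of $P$ is a medial triangulation. Any two of its vertices of degree $5$ are at least $c\sqrt N$ edges apart.
\end{theorem}

Making all the triangles equilateral turns such a boundary into a Riemann sphere with twelve marked points. For distinct $a_1,\dots,a_{12}\in\mathbb C$ put
\[
A(a)=\int_{\mathbb C}\prod_j|z-a_j|^{-1/3}\,dx\,dy,\qquad
\Phi(a)=A(a)\prod_{i<j}|a_i-a_j|^{1/33}.
\]
The function $\Phi$ is M\"obius invariant.

\begin{theorem}\label{asym}
There is a constant $C_0$ such that
\[
V_N=2v_3N-\frac{11\pi}{10}\log N+C_0+o(1).
\]
The function $\Phi$ attains its maximum. If $\vol P_N=V_N-o(1)$, then the marked spheres of the $P_N$ stay in a compact part of moduli space, and all their limit points maximize $\Phi$.
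\end{theorem}

We do not estimate $N_0$, and we do not determine the maximizers of $\Phi$, for which the icosahedron is the natural candidate.

The proof has four parts.

In Section \ref{angles} we recall Rivin's description of the volume by angles \cite{Riv94}. The volume deficit becomes an energy in which the vertices of degree other than $6$ act as charges.

In Section \ref{lower} we bound the energy of an arbitrary group of charges from below. The method adapts the ball construction of Jerrard \cite{Jer} and Sandier \cite{San} to flat cone surfaces, with explicit constants.

In Section \ref{medial} we construct medial competitors with exactly $N$ vertices and any prescribed limiting shape, using Thurston's work \cite{Thu}.

In Section \ref{degen} we show that almost maximal polyhedra do not degenerate, and we compare the two bounds. Separating a renormalized energy from core energies is an idea from Ginzburg--Landau theory \cite{BBH}.

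\section{Angles and volume}\label{angles}

Let $\Lambda(\theta)=-\int_0^\theta\log|2\sin s|\,ds$. We describe a Euclidean triangle, possibly degenerate, by the deviations of its angles from $\pi/3$. These form a point $x$ of
\[
\Delta=\{x\in\mathbb R^3:\ x_1+x_2+x_3=0,\ x_i\ge-\pi/3\}.
\]
The ideal tetrahedron over the triangle has volume $v_3-\delta(x)$, where
\[
\delta(x)=v_3-\sum_i\Lambda(\pi/3+x_i)
\]
(see \cite{Mil}). We call $\delta(x)$ the \emph{cost} of the triangle. It is convex and nonnegative \cite{Riv94}. Following \cite{BPS}, we also use its Legendre transform. For $u\in\mathbb R^3$ put
\[
W(u)=\max_{x\in\Delta}\,\bigl(x\cdot u-\delta(x)\bigr),\qquad
B(x,u)=\delta(x)+W(u)-x\cdot u\ \ge0 .
\]
Neither changes when a constant is added to $u$. Since $\partial\delta/\partial x_i=\log(2\sin(\pi/3+x_i))$, the maximum is attained at the triangle $X(u)$ with sides $e^{u_i}$, if there is such a triangle. Finally, let
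\[
\varphi(y)=\int_0^y\log\bigl(2\sin(\pi/6+s/2)\bigr)\,ds,\qquad
\alpha=5\varphi(\pi/15)=0.08793\ldots
\]

\begin{lemma}\label{calc}
Let $x\in\Delta$ and $\sigma=|x|$.
\begin{itemize}
\item[(a)] If $\sigma\le1/4$, then $1-\sigma/3\le 2\sqrt3\,\delta(x)/\sigma^2\le1+\sigma/2$.
\item[(b)] We have $\delta(x)\ge\varphi(x_i)$, with equality if the other two coordinates are equal. The function $\varphi$ is convex, and for $0\le y\le\pi/3$ we have $\varphi(-y)\ge\varphi(y)$ and $\varphi(-y)\ge\sqrt3\,y^2/4$.
\item[(c)] Let $h(s)=s^2+2|s|^3$. If all $|u_i-u_j|\le1/20$, then
\[
W(u)\le\frac{\sqrt3}6\sum_{i<j}h(u_i-u_j).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $\delta(x)=\sum_i\int_0^{x_i}(x_i-s)\cot(\pi/3+s)\,ds$, and $0\le\cot''\le4$ in the relevant range. So the $i$-th term exceeds $x_i^2/(2\sqrt3)-2x_i^3/9$ by an amount between $0$ and $x_i^4/6$. Now use $|\sum x_i^3|\le\sigma^3/\sqrt6$ and $\sum x_i^4=\sigma^4/2$.

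(b) By convexity, the cheapest triangle with a given angle $\theta$ is isosceles. Its cost is $v_3-2\Lambda(\theta/2)=\varphi(\theta-\pi/3)$. The rest follows from $\varphi''(y)=\frac12\cot(\pi/6+y/2)$.

(c) Let $\bar u$ be the mean of $u$ and let $\nu=|u-\bar u|$. Then $\nu^2=\frac13\sum_{i<j}(u_i-u_j)^2$, and $x\cdot u\le\sigma\nu$. If $\sigma>1/4$, then (a) and convexity give $\delta(x)\ge\sigma/16\ge\sigma\nu$. If $\sigma\le1/4$ and $\sigma\nu>\delta(x)$, then $\sigma<4\nu$. Hence
\[
W(u)\le\frac{\sqrt3}2\,\frac{\nu^2}{1-4\nu/3}\le\frac{\sqrt3}2(\nu^2+2\nu^3).
\]
Finally, $\nu^3\le\frac13\sum_{i<j}|u_i-u_j|^3$.
\end{proof}

For small $\nu$ we also have $X(u)=\sqrt3(u-\bar u)+O(\nu^2)$ and $W(u)=\frac{\sqrt3}2\nu^2+O(\nu^3)$. The leading term of $W$ is the Dirichlet integral of the affine function with vertex values $u$ on a unit equilateral triangle. Moreover, $B(x,u)\ge c|x-X(u)|^2$ on $\Delta$ for small $\nu$.

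Let $T$ be a triangulation of the sphere with $N$ vertices. We always give it the metric in which all triangles are equilateral of side $1$. The \emph{charge} of a vertex is $q_v=6-\deg v$. Thus $q_v\le3$ and $\sum q_v=12$. A vertex with $q_v\ne0$ is a \emph{defect}.

Fix a vertex $o$. An \emph{angle structure} assigns a point $x_t\in\Delta$ to each triangle $t$ not containing $o$, so that the angles add up to $2\pi$ at every vertex $v$ other than $o$ and its neighbors. In other words,
\[
\sum_{t\ni v}x_{t,v}=\frac\pi3q_v .
\]
The structure is \emph{Delaunay} if the two angles opposite an interior edge always have sum at most $\pi$. It is \emph{strict} if these sums are less than $\pi$ and all angles are positive. Its cost is $D(x)=\sum_t\delta(x_t)$.

Let $P$ be a convex ideal polyhedron, and let $T$ be obtained by triangulating its faces in any way. Sending $o$ to infinity in the upper half-space and projecting vertically gives a Delaunay angle structure, with
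\begin{equation}\label{vol}
\vol P=(2N-4-\deg o)\,v_3-D(x).
\end{equation}
Triangles in vertical faces get the angles $0,0,\pi$.

Conversely, suppose that $x$ is strict and that its angle sum at each neighbor of $o$ is less than $\pi$. Consider all the structures with the same sum of opposite angles at every edge. By Rivin's theorem \cite{Riv94}, the cheapest of them comes from a Delaunay triangulation of a convex polygon. So $V_N$ is at least the right side of \eqref{vol}.

\begin{lemma}\label{local}
Let $U$ be a set of vertices of positive charge, none equal or adjacent to $o$, with total charge $p$. In any angle structure, the triangles meeting $U$ cost at least $\alpha p$.
\end{lemma}

\begin{proof}
There are at most $5p$ such triangles. Let $y_t$ be the sum of the $x_{t,v}$ over $v\in U$, so that $\sum y_t=\pi p/3$. Either $y_t=0$, or $\pm y_t$ is a coordinate of $x_t$. By Lemma \ref{calc}(b), $\delta(x_t)\ge\varphi(\max(y_t,0))$. Now apply Jensen's inequality.
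\end{proof}

\section{Lower bounds for the cost}\label{lower}

In this section $x$ is an angle structure, and $o$ is at distance at least $10$ from all the defects. The sums $\sum_{t\ni v}x_{t,v}$ at the six neighbors of $o$ are bounded and add up to $-4\pi$. So if a function $u$ on the vertices takes the same value $u_o$ at these neighbors, then
\begin{equation}\label{pair}
\sum_tx_t\cdot u|_t=\frac\pi3\sum_vq_vu(v)-4\pi u_o .
\end{equation}
If its values there are $u_o+O(\eta)$, then \eqref{pair} holds up to $O(\eta)$. Put $r_0=1.53$, so that $r_0>\sqrt{7/3}$.

\begin{lemma}\label{test}
Let $g$ be a $\frac1{20}$-Lipschitz function on $T$ which is constant on each ball of radius $r_0$ about a defect or about $o$. Consider the triangles which have no defect as a vertex and are within distance $1$ of the support of $\nabla g$. Their total cost is at least
\[
\frac\pi3\sum_vq_vg(v)-4\pi g(o)-\int\bigl(|\nabla g|^2+2|\nabla g|^3\bigr).
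\]
\end{lemma}

\begin{proof}
Join the center of each triangle to the midpoints of its sides. This divides $T$ into cells, one for each vertex. Let $u(v)$ be the mean of $g$ over the cell of $v$. The cell of a vertex of degree $6$ lies within $\sqrt{7/3}$ of each neighbor of that vertex. So $u$ is constant on the closed star of every defect, and on that of $o$. Thus only the triangles in the statement contribute to \eqref{pair}. As $\delta(x_t)\ge x_t\cdot u|_t-W(u|_t)$, it remains to bound $\sum_t W(u|_t)$.

Let $vw$ be an edge joining two vertices of degree $6$. Translation along $vw$ takes the cell of $v$ to the cell of $w$ without meeting a defect. So $u(w)-u(v)$ is the mean of $\partial_eg(z+se)$ over $z$ in the cell of $v$ and $0\le s\le1$, where $e$ is the direction of the edge. For fixed $s$, the map $(z,e)\mapsto(z+se,e)$ is injective and preserves area. Here $e$ runs over the six lattice directions at $z$, and a cell has area $\sqrt3/2$. Lemma \ref{calc}(c) and Jensen's inequality now give
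\[
\sum_tW(u|_t)\le\frac{\sqrt3}6\cdot\frac2{\sqrt3}\int\sum_eh(\partial_eg)
\le\int\bigl(|\nabla g|^2+2|\nabla g|^3\bigr),
\]
since $\sum_e(\partial_eg)^2=3|\nabla g|^2$.
\end{proof}

Call a set $S$ of defects \emph{$\tau$-isolated} if $o$ and all the other defects lie in one component of the complement of the closed $(\tau+10)$-neighborhood of $S$.

\begin{lemma}\label{growth}
Let $S$ be $\tau$-isolated, with total charge $q\ge1$. Take a forest of edges of $T$ with vertex set $S$, having $k$ edges and $m$ components. Let
\[
\ell_0\ge\max\Bigl(19q,\ 2k+\frac\pi3r_0(6m-q)\Bigr).
\]
Then the triangles which lie in the $(\tau+10)$-neighborhood of $S$ and have no defect as a vertex cost at least
\[
\frac{\pi q}{60}\log\frac{5\pi q\tau}{3\ell_0}-\frac{\pi^2q^2}{180\,\ell_0}.
\]
\end{lemma}

\begin{proof}
To \emph{fill} a compact set means to add all the components of its complement which do not contain $o$. To \emph{grow} a connected set for time $s$ means to fill its closed $s$-neighborhood. We will grow disjoint filled connected sets $K_j$ whose union contains $S$. Let $q_j$ be the total charge in $K_j$. Whenever two of the sets meet, we replace the family by the components of its filled union. This happens finitely often, and it does not increase the total perimeter.

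Between these events, the boundary of a growing set moves through a flat region. It consists of circular arcs and segments meeting at reflex corners. By Gauss--Bonnet its total turning is $\frac\pi3(6-q_j)$. A reflex corner of angle $\theta$ contributes $-\theta$ to the turning and $-2\tan(\theta/2)$ to the derivative of the length, and filling a hole only shortens the boundary. So the perimeter of $K_j$ increases at rate at most $\frac\pi3(6-q_j)$. (This is Fiala's inequality \cite{Fia}; see also \cite{BZ}.)

Start with the trees of the forest, whose total perimeter is $2k$, and grow all the sets for time $r_0$. The total perimeter is then at most $\ell_0$. Reset the clock, and for $0\le s\le\tau$ grow \emph{only the sets with $q_j\neq0$}. Let $n(s)=\sum|q_j|\ge q$. At most $n(s)$ sets are growing, so the total perimeter is at most
\[
\ell(s)=\ell_0+\frac\pi3\int_0^s(6n-q)\ \ge\ \ell_0+\frac{5\pi}3qs .
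\]
Put $f(s)=\pi q/(6\ell(s))$, which is less than $1/20$, and define
\[
g=\int_0^\tau f(s)\sum_j\sgn(q_j)\,\mathbf 1_{K_j(s)}\,ds .
\]
The time at which a growing set reaches a point is a $1$-Lipschitz function of the point. Different sets, and different time intervals, sweep out disjoint regions. So $g$ satisfies the hypotheses of Lemma \ref{test}. The coarea formula gives $\int|\nabla g|^p\le\int_0^\tau f^p\ell\,ds$ for $p=2,3$. Also $g(o)=0$ and $\sum q_vg(v)=\int_0^\tau fn\,ds$.

Since $n\ge q$,
\[
\frac\pi3fn-f^2\ell=\frac{\pi^2q(2n-q)}{36\,\ell}\ge\frac{\pi^2q(6n-q)}{180\,\ell}=\frac{\pi q}{60}\,\frac{\ell'}{\ell}.
\]
Finally, $2\int_0^\tau f^3\ell\,ds\le\pi^2q^2/(180\,\ell_0)$ by the lower bound on $\ell$. Lemma \ref{test} completes the proof.
\end{proof}

The next estimate is what excludes extra defects.

\begin{theorem}\label{gap}
Let $S$ be $\tau$-isolated, with total charge $1$, and suppose that $S$ has more than one element. Then the triangles in the $(\tau+10)$-neighborhood of $S$ cost at least
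\[
\frac\pi{60}\log\tau+0.1038 .
\]
\end{theorem}

\begin{proof}
Let the negative charges in $S$ add up to $-d$. Then $d\ge1$, the positive charges add up to $d+1$, and $|S|\le2d+1$. Lemmas \ref{local} and \ref{growth} count different triangles. So the cost exceeds $\frac\pi{60}\log\tau$ by at least
\begin{equation}\label{exc}
\alpha(d+1)-\frac\pi{60}\log\frac{3\ell_0}{5\pi}-\frac{\pi^2}{180\,\ell_0}.
\end{equation}
The forest without edges always allows $\ell_0=\frac\pi3r_0(12d+5)$. With this choice \eqref{exc} increases with $d$. It exceeds $0.14$ for $d=2$, and $0.087$ for $d=1$.

It remains to treat $d=1$, where $S$ contains one vertex of degree $7$. Suppose first that this vertex is adjacent to no other element of $S$. Then its seven triangles have not been counted. By Lemma \ref{calc}(b) they cost at least $7\varphi(-\pi/21)>0.06$, which is enough.

Otherwise there is a forest with $k=1$ and $m\le2$. We may then take $\ell_0=19.63>2+\frac{11\pi}3r_0$, and \eqref{exc} exceeds
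\[
0.17586-0.06920-0.00280>0.1038.\qedhere
\]
\end{proof}

\section{Medial triangulations}\label{medial}

\subsection*{The potential}
Identify $T$ conformally with the Riemann sphere so that $o=\infty$. If the defects are at the points $z_i$ and have charges $q_i$, then the metric of $T$ is $\varrho\,|dz|$, where
\begin{equation}\label{rho}
\varrho=\lambda\prod_i|z-z_i|^{-q_i/6}
\end{equation}
for some $\lambda>0$ (see \cite{Tro}). Put $G=\frac12\log\varrho$.

Consider a sequence of triangulations for which $\lambda\to\infty$ and the $z_i$ are bounded in number and in modulus. Let $z_j$ be a vertex of degree $5$ which stays away from the other $z_i$. Integrating \eqref{rho}, we find that near $z_j$ and near $o$, respectively,
\begin{equation}\label{expand}
G=\gamma_j-\tfrac1{10}\log r+O\bigl((r/\lambda)^{6/5}\bigr),\qquad
G=-\tfrac12\log\lambda+\log r+O(r/\lambda).
\end{equation}
Here $r$ is the distance in $T$ to the vertex in question, and
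\[
\gamma_j=\tfrac35\log(\lambda b_j)+\tfrac1{10}\log\tfrac65,\qquad b_j=\prod_{i\ne j}|z_j-z_i|^{-q_i/6}.
\]
The error terms are harmonic, so they can be differentiated. In particular $|\nabla^kG|=O(r^{-k})$ for $k\ge1$.

Suppose now that the defects are twelve points of charge $1$ which converge to distinct points $a_j$. Comparing areas gives $\lambda^2A(a)\sim\frac{\sqrt3}2N$. By Green's formula, the integral of $|\nabla G|^2$ outside the unit balls about $o$ and the defects is
\begin{equation}\label{E}
\pi\log\lambda+\frac\pi6\sum_j\gamma_j+o(1)=E_N(a)+o(1),
\end{equation}
where
\[
E_N(a)=\frac{11\pi}{10}\log\frac{\sqrt3\,N}{2\Phi(a)}+\frac\pi5\log\frac65 .
\]

Let $\chi_v$ be the piecewise affine function which is $1$ at $v$ and $0$ at the other vertices. Define
\[
Y(G)_{t,v}=2\int_t\nabla G\cdot\nabla\chi_v .
\]
These numbers add up to $0$ in each triangle. By Green's formula they add up to $\frac\pi3q_v$ around each vertex $v$ not equal or adjacent to $o$. If $m_t$ is the mean of $\nabla G$ over $t$, then
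\begin{equation}\label{Y}
|Y(G)_t|^2=\tfrac32|m_t|^2,\qquad \frac{|Y(G)_t|^2}{2\sqrt3}=\operatorname{area}(t)\,|m_t|^2 .
\end{equation}

For a function $\omega$ on the edges and a positively oriented triangle $t=uvw$, put $(d\omega)_{t,u}=\omega(uw)-\omega(uv)$. Adding $d\omega$ to an angle structure changes no angle sum in a triangle or around an interior vertex. The Cauchy--Riemann equations show that locally $Y(G)=d\omega$, where $\omega(e)$ is the mean over $e$ of the harmonic conjugate of $-2G$.

\subsection*{Two models}
In each model, $r$ is the distance to the center.

The \emph{cone model} is the infinite triangulation whose only defect is a vertex of degree $5$ at its center. Let $u^0=-\frac1{10}\log r$, with the value $0$ at the center, and let $y^0=Y(u^0)$. By symmetry, the five central triangles have angles $2\pi/5,\,3\pi/10,\,3\pi/10$. On all the others $r\ge\sqrt3/2$, so $|y^0_t|<0.15$ by \eqref{Y}. Hence $y^0$ is strict. Call an angle structure on this model \emph{admissible} if it is strict and equals $y^0$ on all but finitely many triangles.

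The \emph{apex model} is the triangular lattice in $\mathbb C$ with the six triangles at $0$ removed. Let $u^0=\log r$. Let $y^0$ be given by the angles of the straight triangles spanned by the images of the vertices under $\zeta\mapsto1/\zeta$. This structure is strict, its angle sums on the boundary are $2\pi/3$, and it is the only one we call admissible. The side lengths are $|v-w|/|vw|$, so $y^0_t=X(u^0|_t)$. Also $y^0=Y(u^0)+d\omega^0$, where $\omega^0(vw)$ is the mean of $2\arg\zeta$ over the edge minus $\arg v+\arg w$. Thus $\omega^0=O(r^{-2})$.

In either model, let $H_n$ be the union of the triangles within $n$ edges of the center, and let $I_n$ be the integral of $|\nabla u^0|^2$ over $H_n\cap\{r\ge1\}$. For admissible $y$ and arbitrary $x$, put
\begin{gather*}
e(y)=\lim_n\Bigl(\sum_{t\subset H_n}\delta(y_t)-I_n\Bigr),\qquad
w=\lim_n\Bigl(\sum_{t\subset H_n}W(u^0|_t)-I_n\Bigr),\\
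B(x)=\sum_tB(x_t,u^0|_t).
\end{gather*}
The limits exist because $\delta(y_t)$ and $W(u^0|_t)$ both equal $\int_t|\nabla u^0|^2+O(r^{-3})$. We write $w_5$ for the constant $w$ of the cone model and $w_\infty$ for that of the apex model. Let $e_*$ be the infimum of $e(y)$ over the admissible structures on the cone model.

\begin{lemma}\label{models}
\begin{itemize}
\item[(a)] In the apex model, $e(y^0)=-w_\infty$.
\item[(b)] Every Delaunay structure $x$ on the cone model has $B(x)-w_5\ge e_*$.
\item[(c)] $e_*<0.0992$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y$ be admissible in either model. Only the vertices on the outer boundary $\partial H_n$ contribute to $\sum_{t\subset H_n}y_t\cdot u^0|_t$. There $y=Y(u^0)+O(n^{-2})$, so the sum equals
\[
2\int_{\partial H_n}u^0\,\partial_\nu u^0+o(1)=2I_n+o(1).
\]
By the definition of $B$, this means that $e(y)=B(y)-w$. Part (a) follows.

For (b), we may assume that $B(x)$ is finite. Since $y^0_t-X(u^0|_t)=O(r^{-2})$, the sum $B(y^0)$ is finite and $x-y^0$ is square summable. By convexity of $B$, it suffices to treat $(1-\eta)x+\eta y^0$ for small $\eta>0$. So we may assume that $x$ is strict.

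The cone is simply connected, so $x-y^0=d\omega$ for some $\omega$. Truncate $\omega$ at a large level, and then multiply it by a logarithmic cutoff which equals $1$ on a large ball. Balls in the model grow quadratically, so the Dirichlet sum of the cutoff can be made arbitrarily small. This gives finitely supported $\omega_n$ such that $d\omega_n\to d\omega$ in $\ell^2$, and such that $\omega_n=\omega$ on any given finite set when $n$ is large. Outside a fixed finite set, $x$ and $y^0+d\omega_n$ are uniformly small. So $y^0+d\omega_n$ is admissible for large $n$, and $B(y^0+d\omega_n)\to B(x)$. This proves (b).

For (c), the five central triangles of $y^0$ cost $\alpha$. On any other triangle, Lemma \ref{calc}(a), formula \eqref{Y} and Jensen's inequality give
\[
\delta(y_t^0)\le\int_t\bigl(|\nabla u^0|^2+0.613\,|\nabla u^0|^3\bigr).
\]
These triangles lie in $\{r\ge\sqrt3/2\}$. Therefore
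\[
e(y^0)\le\alpha+\frac\pi{60}\log\frac2{\sqrt3}+0.613\cdot\frac{5\pi}{3000}\cdot\frac2{\sqrt3}
<0.08794+0.00754+0.00371<0.0992.\qedhere
\]
\end{proof}

\subsection*{Competitors}
We use the following results of Thurston \cite[Theorems 0.1 and 0.2]{Thu}, as completed by Engel and Smillie \cite[\S\S2--3]{ES}. There is a lattice $\mathcal L\subset\mathbb C^{1,9}$ whose vectors $\xi$ of positive norm give the triangulations of the sphere with all degrees at most $6$. The number of triangles is $\xi\cdot\xi$. As a $\mathbb Z$-lattice, $\mathcal L$ is even and unimodular of signature $(2,18)$. On an open subset of the positive cone, the direction of $\xi$ continuously determines a flat sphere with twelve cone angles $5\pi/3$, up to scale. Every such sphere arises in this way.

\begin{lemma}\label{dense}
Let $a_1,\dots,a_{12}$ be distinct. For all large $N$ there is a medial triangulation $T_N$ with $N$ vertices, such that the marked spheres of the $T_N$ converge to $(\widehat{\mathbb C},a)$.
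\end{lemma}

\begin{proof}
Let $Q(\xi)=\xi\cdot\xi/2$. Rational directions are dense, so it suffices to do the following. Given $\xi_0\in\mathcal L$ with $Q(\xi_0)>0$, we find for each large $n$ a vector $\xi\in\mathcal L$ with $Q(\xi)=n$, whose direction tends to that of $\xi_0$. We then take $n=N-2$.

Being even, unimodular and indefinite, $\mathcal L$ contains isotropic vectors $f_1,f_2$ with $f_1\cdot f_2=1$. The orthogonal complement of $f_1,f_2,\xi_0$ contains a negative definite rational subspace of dimension $15$. A negative definite rational form in at least four variables represents $-1$. So this complement contains pairwise orthogonal vectors $\eta_1,\dots,\eta_4\in\mathcal L$ with a common value $Q(\eta_i)=-m<0$.

Choose $0\le j<m$ with $j\equiv n\pmod m$, and put $\xi_1=f_1+jf_2$. Let $k$ be the least positive multiple of $m$ such that $Q(k\xi_0+\xi_1)\ge n$. Then $Q(k\xi_0+\xi_1)=n+md$ for an integer $0\le d=O(\sqrt n)$. Write $d=\sum d_i^2$ as a sum of four squares, and take $\xi=k\xi_0+\xi_1+\sum d_i\eta_i$.
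\end{proof}

Put $D_N=(2N-10)v_3-V_N$.

\begin{theorem}\label{upper}
For any distinct $a_1,\dots,a_{12}$,
\[
D_N\le E_N(a)-w_\infty+12e_*+o(1).
\]
\end{theorem}

\begin{proof}
Take $T_N$ from Lemma \ref{dense}. Choose vertices $o$ tending to $\infty$, and move them to $\infty$ by M\"obius maps tending to the identity. Fix an admissible $y$ on the cone model. Let $x$ be $Y(G)$ with two corrections. Near each defect, add $y-y^0$. Near $o$, add $d\omega$, where $\omega=\omega^0$ on the edges within distance $\sqrt\lambda$ of $o$ and $\omega=0$ elsewhere.

Let $r$ be the distance to the nearest of the thirteen special vertices. By \eqref{expand}, $x$ converges to $y$ on bounded neighborhoods of the defects, and to $y^0$ on bounded neighborhoods of $o$. Elsewhere $x_t=O(1/r)$. So for large $N$ the structure $x$ is strict, with boundary angle sums less than $\pi$. It follows that $D_N\le D(x)$.

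By \eqref{Y}, $\delta(x_t)=\int_t|\nabla G|^2+O(r^{-3})$ uniformly in $N$. There are $O(r)$ triangles at distance about $r$. Dominated convergence, \eqref{E} and Lemma \ref{models}(a) therefore give
\[
D(x)=E_N(a)-w_\infty+12e(y)+o(1).
\]
Take the infimum over $y$.
\end{proof}

\section{Almost maximal polyhedra}\label{degen}

Consider a sequence of convex ideal polyhedra $P$ with $N\to\infty$ vertices and $\vol P\ge V_N-1$. Triangulate their faces in any way. We suppress the index and pass to subsequences freely. The positive constants $c,C$ do not depend on $N$. By \eqref{vol} and Theorem \ref{upper}, the angle structure of $P$ satisfies
\begin{equation}\label{apriori}
D(x)\le\frac{11\pi}{10}\log N+C
\end{equation}
for any choice of $o$.

\begin{lemma}\label{bounded}
The number of defects is bounded. If $o$ is a vertex farthest from the set of defects, then its distance $R$ from that set is at least $c\sqrt N$.
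\end{lemma}

\begin{proof}
Let $p$ be the total positive charge. There are at most $2p$ defects, and their degrees add up to at most $12p$. Lemma \ref{local}, applied with $o$ of degree at most $5$, gives $p\le C\log N$.

Now choose $o$ as in the statement. Every point is joined to a defect by a segment of length at most $R+1$. Comparing areas gives $R^2\ge cN/p$, so $R\to\infty$.

We count the cost of three disjoint families of triangles. First let $r$ be the distance to $o$. Apply Lemma \ref{test} to the function which equals $\log(4r/R)$ for $20\le r\le R/4$ and is constant on either side of this range. Circles of radius $r<R$ about $o$ have length at most $2\pi r$. So the triangles within $R/3$ of $o$ cost at least $2\pi\log R-C$. Next, Lemma \ref{growth} applies to the set of all the defects, with $q=12$, $\tau=R/3$ and $\ell_0=Cp$. Finally we use Lemma \ref{local}. In total,
\[
D(x)\ge2\pi\log R+\frac\pi5\log\frac Rp+\alpha p-C
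\ge\frac{11\pi}{10}\log N+\alpha p-\frac{13\pi}{10}\log p-C .
\]
By \eqref{apriori}, $p$ is bounded.
\end{proof}

From now on $o$ is as in Lemma \ref{bounded}. Normalize \eqref{rho} so that the set $Z$ of defects contains $0$ and has diameter $1$ in the $z$-plane. We may assume that the number of defects and their charges are constant, and that the $z_i$ converge. The \emph{charge} of a limit point is the sum of the charges tending to it.

\begin{lemma}\label{compact}
Exactly twelve limit points $a_1,\dots,a_{12}$ have charge $1$, and the others have charge $0$. Moreover, $\lambda^2A(a)\sim\frac{\sqrt3}2N$.
\end{lemma}

\begin{proof}
\emph{Clusters.} We may assume that all ratios of distances $|z_i-z_j|$ converge in $[0,\infty]$. Call a nonempty proper subset $I\subset Z$ a \emph{cluster} if $\diam I=o(\rho_I^+)$, where $\rho_I^+$ is the distance from $I$ to $Z\setminus I$. Singletons are clusters. Any two clusters are nested or disjoint. The set $Z$, and each cluster with more than one point, is partitioned by its maximal proper subclusters, which we call its \emph{children}. It has at least two of them.

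Let $Q_I$ be the total charge of $I$, and fix a point $z_I\in I$. For $4\diam I\le\rho=|z-z_I|\le\rho_I^+/4$, formula \eqref{rho} gives
\[
\rho\,\varrho(z)\asymp L_I(\rho):=L_I^+\,(\rho/\rho_I^+)^{1-Q_I/6}
\]
for a suitable number $L_I^+$. Thus $L_I(\rho)$ is, up to a constant, the length in $T$ of the circle of radius $\rho$. If $|I|>1$, put $\rho_I^-=\diam I$. If $|I|=1$, define $\rho_I^-$ by $L_I(\rho_I^-)=1$. Put
\[
L_I^-=L_I(\rho_I^-),\qquad M_I=\log(\rho_I^+/\rho_I^-),\qquad \rho_Z^-=1,\qquad L_Z^-=\lambda .
\]
If $I$ is a child of $J$, then $L_I^+\asymp L_J^-$.

Let $J$ be $Z$ or a cluster with more than one point. The \emph{piece} of $J$ is the disk of radius $4\rho_J^-$ about a point of $J$, with the disks of radii $\rho_I^+/4$ about its children removed. In $T$ it has diameter $O(L_J^-)$ and area $O((L_J^-)^2)$. The region outside the disk of $Z$ has diameter $O(\lambda)$ and area $O(\lambda^2)$.

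At least three components of the complement of a piece contain vertices of $T$. On the other hand, a set of diameter less than $1/10$ lies in the open star of a vertex. The complement of that star is connected and contains all the other vertices. So a piece is not that small. It follows that all $L_I^\pm\ge c$, that $\lambda\ge c$, and that $M_I\ge-C$.

\emph{A test function.} Fix a large constant $K$. Let $g_I$ be the continuous function which equals
\[
\frac{Q_I}{12}\log\frac{\rho_I^+}{K|z-z_I|}\qquad\text{for } K\rho_I^-\le|z-z_I|\le\rho_I^+/K,
\]
and is constant on either side of this annulus. If $Q_I=6$, multiply it by a small constant. Define $g_\infty$ in the same way, with the value $-\log(|z|/K)$ for $K\le|z|\le\lambda/K$. If an annulus is empty, the corresponding function is $0$.

We apply Lemma \ref{test} to $g_\infty+\sum g_I$. The annuli are disjoint. They are separated from the defects and from $o$ by collars of width at least $c\log K$. If $Q_I\ne6$, then $|\nabla g_I|=O(1/L_I(\rho))$, while $L_I(\rho)\ge cK^{1/6}$ on the annulus and varies geometrically. So the Lipschitz condition holds and the cubic term is bounded. The contribution of such a cluster is, up to $O(1)$,
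\[
\frac\pi{72}Q_I^2M_I=\frac\pi{60}\Bigl(Q_I\log\frac{L_I^+}{L_I^-}+Q_I(Q_I-1)M_I\Bigr).
\]
In the same way, $g_\infty$ contributes $2\pi\log\lambda-O(1)$. A cluster with $Q_I=6$ has $L_I^+=L_I^-$ and contributes at least $cM_I-C$.

The sum $\sum_IQ_I\log(L_I^+/L_I^-)$ telescopes to $12\log\lambda+O(1)$. Let $M$ be the sum of $\max(M_I,0)$ over the clusters with $Q_I\notin\{0,1\}$. We obtain
\begin{equation}\label{tree}
D(x)\ge\frac{11\pi}5\log\lambda+cM-C .
\end{equation}

\emph{Conclusion.} A set of charge at most $12$ has a child of charge at most $6$. Descend from $Z$ to a single defect through such children. Along the way the lengths $L_I(\rho)$ never increase by more than a bounded factor. They decay geometrically except in annuli of charge $6$. This gives a path from $o$ to a defect, and shows that
\[
c\sqrt N\le R\le C\lambda(1+M).
\]
Together with \eqref{apriori} and \eqref{tree}, this forces $M\le C$ and $\lambda\ge c\sqrt N$.

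Now $M_I\to\infty$ if $|I|>1$, and also if $I$ is a singleton child of $Z$. So all these clusters have charge $0$ or $1$, which proves the first assertion. The remaining clusters are singletons and have charge at most $3$. Hence lengths decay geometrically in all the annuli. A disk of radius $\varepsilon$ about a limit point therefore has area $O(\varepsilon^{5/3}\lambda^2)+o(\lambda^2)$ in $T$. Outside these disks, $\varrho/\lambda$ converges uniformly to $\prod|z-a_j|^{-1/6}$, and it is $O(|z|^{-2})$ at infinity. The area of $T$ is $\frac{\sqrt3}2(N-2)$, so the second assertion follows.
\end{proof}

Call a limit point \emph{good} if only one defect tends to it, and \emph{bad} otherwise. The defect at a good point has degree $5$. Let $\beta$ be the number of bad points.

\begin{theorem}\label{lowerthm}
Along the sequence,
\[
D(x)\ge E_N(a)-w_\infty+12e_*+0.0046\,\beta-o(1).
\]
\end{theorem}

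\begin{proof}
Fix a small $\varepsilon>0$. Let $a'$ be a bad point, of charge $Q\in\{0,1\}$, and let $b=\prod_{a_j\ne a'}|a'-a_j|^{-1/6}$. On the disk $|z-a'|\le2\varepsilon$ consider
\[
U=\frac12\log(\lambda b)-\frac Q{12}\log\max(|z-a'|,\varepsilon).
\]
On the annulus $\varepsilon\le|z-a'|\le2\varepsilon$ we have $G-U=O(\varepsilon)+o(1)$, and the gradient of $G-U$ in the variable $z$ is bounded. Let $u=U$ for $|z-a'|\le\varepsilon$, and let $u=G$ away from the disks of radius $2\varepsilon$ about the bad points. On each annulus, interpolate by a cutoff whose gradient is $O(1/\varepsilon)$. This changes the Dirichlet integral over the annulus by $O(\varepsilon)+o(1)$. At the defect $z_j$ tending to a good point, put $u(z_j)=\gamma_j$.

By the definition of $B$,
\begin{equation}\label{split}
D(x)=\sum_tx_t\cdot u|_t-\sum_tW(u|_t)+\sum_tB(x_t,u|_t).
\end{equation}
We estimate the three sums in turn.

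\emph{The first sum.} For a bad point $a_j$ of charge $1$, put $r_j=\frac65\lambda b\,\varepsilon^{5/6}$. The value of $u$ on the disk about $a_j$ is
\[
\tfrac35\log(\lambda b)+\tfrac1{10}\log\tfrac65-\tfrac1{10}\log r_j .
\]
By \eqref{pair}, \eqref{expand} and Lemma \ref{compact}, the same computation as in \eqref{E} shows that the first sum is $2F+o(1)$, where
\[
F=E_N(a)-\frac\pi{60}\sum_{a_j\text{ bad}}\log r_j .
\]

\emph{The second sum.} Green's formula shows that the integral of $|\nabla u|^2$ outside the unit balls about $o$ and the good defects is $F+O(\varepsilon)+o(1)$. Let $r$ be the distance to the nearest of these vertices. Then
\[
W(u|_t)=\int_t|\nabla u|^2+O_\varepsilon(r^{-3}).
\]
The only exceptions are the $O(\lambda)$ triangles meeting the circles $|z-a'|=\varepsilon$, where both terms are $O_\varepsilon(\lambda^{-2})$. Near $o$ and near each good defect, $u$ minus a constant converges to the function $u^0$ of the corresponding model. By dominated convergence, the second sum is
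\[
F+w_\infty+w_5\cdot\#\{\text{good points}\}+O(\varepsilon)+o(1).
\]

\emph{The third sum.} All its terms are nonnegative. Near a good defect we may assume that $x$ converges to a Delaunay structure on the cone model. By Fatou's lemma and Lemma \ref{models}(b), each good point contributes at least $e_*+w_5-o(1)$.

On the disk of radius $\varepsilon$ about a bad point, $u$ is constant, so $B(x_t,u|_t)=\delta(x_t)$ there. If the point has charge $0$, the disk contains the star of a vertex of positive charge. It then contributes at least $\alpha$, by Lemma \ref{local}.

Suppose that the point is $a_j$, of charge $1$. Integrating \eqref{rho} shows that the defects in the disk are at distance at least $(1-O(\varepsilon)-o(1))\,r_j$ from its boundary. So they are $\tau$-isolated for some $\tau$ of this size, with their $(\tau+10)$-neighborhood inside the disk. By Theorem \ref{gap} and Lemma \ref{models}(c), the disk contributes at least
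\[
\frac\pi{60}\log r_j+e_*+0.0046-O(\varepsilon)-o(1).
\]

Substitute these estimates in \eqref{split}. The terms involving $r_j$ and $w_5$ cancel. Letting $\varepsilon\to0$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\vol P\ge V_N-1/250$ along the sequence. Since $\deg o=6$, formula \eqref{vol} gives $D(x)\le D_N+0.004$. Comparing Theorems \ref{upper} and \ref{lowerthm}, for the same configuration $a$, we find that $\beta=0$. So along a subsequence the triangulations are medial. Their defects converge to distinct points and $\lambda\asymp\sqrt N$, so the defects are at mutual distances at least $c\sqrt N$.

This applies to a subsequence of any such sequence. Hence there are $N_0$ and $c>0$ for which the conclusion holds, whenever $N\ge N_0$, for every triangulation of the faces of $P$.

Suppose that some face of $P$ is not a triangle. Then two of these triangulations differ by a flip. The flip raises the degrees of two vertices which are at most two edges apart. Both triangulations are medial, so both vertices have degree $5$ before the flip. This is impossible when $N$ is large.
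\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
Suppose that $\vol P_N=V_N-o(1)$. By the preceding proof, every subsequence has a further subsequence along which the marked spheres converge to a configuration $a$ of twelve distinct points. Along it, Theorems \ref{lowerthm} and \ref{upper} give, for every configuration $a'$,
\[
E_N(a)-o(1)\le D_N+w_\infty-12e_*\le E_N(a')+o(1).
\]
Hence $\Phi(a)\ge\Phi(a')$, so $a$ maximizes $\Phi$. Taking $a'=a$ gives the expansion, with
\[
C_0=\frac{11\pi}{10}\log\frac{2\max\Phi}{\sqrt3}-\frac\pi5\log\frac65-10v_3+w_\infty-12e_* .\qedhere
\]
\end{proof}

\begin{remark}
The only non-elementary numerical input is
\[
\alpha=5\bigl(3\Lambda(\pi/3)-2\Lambda(\pi/5)\bigr).
\]
The constant $1/250$ comes from the gap between the bounds $0.0992$ and $0.1038$. Neither bound is sharp.
\end{remark}

\end{document}
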